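\documentclass[11pt]{amsart}
\usepackage[top=1.3in, bottom=1.3in, left=1.3in, right=1.3in]{geometry}
\usepackage{amssymb}
\usepackage{amsthm}
\title[Undecidability of Tartar's Compactness Problem]{Infinite Lamination and the Undecidability of Tartar's Compactness Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\qc}{\mathrm{qc}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\im}{im}

\begin{document}

\begin{abstract}
We prove that no algorithm can decide, given a finite set $K$ of integer matrices without rank-one connections, whether approximate solutions of $\nabla u\in K$ are compact. This holds with the number and the size of the matrices fixed, in contrast with the algebraic test of Faraco and Sz\'ekelyhidi for $2\times 2$ matrices. The proof runs the Euclidean algorithm, and then a universal Turing machine, inside a hierarchy of laminates. A localization theorem for quasiconvex hulls shows that no other microstructure can bypass the computation.
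\end{abstract}

\maketitle

\section{Introduction}

Many nonlinear systems of partial differential equations can be written as an inclusion $\nabla u\in K$, where $K$ is a set of matrices. A basic problem of compensated compactness, going back to Tartar \cite{Tartar1}, is to determine the sets $K$ for which the gradients of approximate solutions cannot oscillate. For finite $K$ this is the $N$-gradient problem for approximate solutions, which models the formation of microstructure in crystals \cite{Muller}. Oscillation is possible whenever $K$ has a \emph{rank-one connection}, that is, two elements whose difference has rank one. There is no other obstruction if $K$ has two elements, by Ball and James \cite{BJ1}, or three, by \v{S}ver\'ak \cite{Sverak1}. With four elements the $T_4$ configuration appears. It was found by several authors independently, among them Aumann and Hart \cite{AH} and Tartar \cite{Tartar2}, and it underlies the counterexamples to elliptic regularity of M\"uller and \v{S}ver\'ak \cite{MS}.

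For $2\times2$ matrices the problem is solved. Building on \cite{Sverak2, Sz}, Faraco and Sz\'ekelyhidi \cite{FS} proved that rank-one connections and $T_4$ configurations are the only obstructions, so that compactness is an algebraic condition which can be tested by an algorithm. For larger matrices there are more obstructions: Kirchheim, M\"uller and \v{S}ver\'ak \cite{KMS} found one consisting of six $3\times 2$ matrices. The associated hulls have been described in certain subspaces \cite{AG, MP, MR}, but to our knowledge it has remained open whether any algebraic or algorithmic criterion for compactness exists in general.

We show that neither exists. Our starting point is an idea of Backman \cite{Backman}, who modeled the Euclidean algorithm by chip-firing on a metric graph. In his construction a pair of moves performs a subtraction, auxiliary chips absorb the side effects, and an incommensurable input produces an infinite run which converges. He also glued copies of the construction together so that one could recharge another. Backman and Huynh \cite{BH} later did the same for network flows. Here the moves split a matrix along a rank-one segment, and an infinite run converges to a microstructure. Recharging allows us to remove all rank-one connections, leaving a set which supports oscillation only if the run is infinite.

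The Euclidean algorithm gives a line of finite sets $K_t$ for which compactness depends on the continued fraction of $t$ (Theorem \ref{euclid}). It follows that no countable list of algebraic configurations accounts for all failures of compactness. Replacing the Euclidean algorithm by a universal machine gives undecidability (Theorem \ref{main}). The main difficulty is that microstructures need not be laminates, and we deal with it first (Theorem \ref{local}).

\section{Quasiconvex Hulls and Flower Sets}

Let $\Omega=(0,1)^2$ and let $K\subset\R^{m\times2}$ be compact. An \emph{approximate solution} for $K$ is a uniformly Lipschitz sequence $u_j:\overline\Omega\to\R^m$ with $\dist(\nabla u_j,K)\to0$ in $L^1(\Omega)$. We say that $K$ \emph{has compactness} if for every approximate solution a subsequence of $\nabla u_j$ converges in $L^1(\Omega)$. An \emph{entire solution} for $K$ is a Lipschitz map $u:\R^2\to\R^m$ with $\nabla u\in K$ almost everywhere. A rank-one connection gives an entire solution whose gradient takes exactly two values, on complementary half-planes.

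A continuous function $f:\R^{m\times2}\to\R$ is \emph{quasiconvex} if $f(A)\le\int_\Omega f(A+\nabla\varphi)$ for all $A$ and all Lipschitz $\varphi$ vanishing on $\partial\Omega$. It is \emph{rank-one convex} if it is convex on every line whose direction has rank one. Convex functions are quasiconvex, and quasiconvex functions are rank-one convex. If $f$ is an affine function plus a linear combination of $2\times2$ minors, then both $f$ and $-f$ are quasiconvex. The hull $K^{\qc}$ is the set of $A$ such that $f(A)\le 0$ whenever $f$ is quasiconvex and $f\le0$ on $K$. The hull $K^{\rc}$ is defined in the same way with rank-one convex functions. Both are compact, $(K^{\qc})^{\qc}=K^{\qc}$, and
$$K\subset K^{\rc}\subset K^{\qc}\subset\conv K.$$
We use two standard consequences of Morrey's lower semicontinuity theorem and Zhang's truncation lemma; see \cite[Section 4]{Muller}.

\smallskip
Fact 1: A matrix $A$ lies in $K^{\qc}$ if and only if there is an approximate solution for $K$ with $u_j(x)=Ax$ on $\partial\Omega$. One may also require that $u_j\to Ax$ uniformly.

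\smallskip
Fact 2: If uniformly Lipschitz maps $u_j$ on an open set converge locally uniformly to $u$, and $\dist(\nabla u_j,K)\to0$ in $L^1_{\rm loc}$, then $\nabla u\in K^{\qc}$ almost everywhere.

\smallskip
By Fact 1, a set with $K^{\qc}\ne K$ does not have compactness. We say that a compactly supported probability measure $\nu$ \emph{represents} $A$ if $f(A)\le\int f\,d\nu$ for all quasiconvex $f$. Equality then holds for affine functions and for minors. Taking a limit of the distributions of $\nabla u_j$ in Fact 1, we see that each $A\in K^{\qc}$ is represented by a measure on $K$.

Rank-one convex hulls can be localized. Kirchheim \cite[Theorem 4.7]{Kirchheim} proved that for every bounded set $B$ of matrices,
\begin{equation}\label{kirch}
K^{\rc}\cap B=\big((K\cap B)\cup(K^{\rc}\cap\partial B)\big)^{\rc}\cap B.
\end{equation}
Localization fails in general for quasiconvex hulls; see \cite{FS}. We prove a substitute under a hypothesis on exact solutions, in the spirit of the incompatible sets of \cite{BJ2, KS}.

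\begin{theorem}\label{local}
Let $K\subset\R^{m\times2}$ be compact and $H=K^{\qc}$. Let $C_1,\dots,C_l$ be closed convex sets such that every entire solution for $H$ has its gradient in a single $C_i$ almost everywhere. For $J\subset\{1,\dots,l\}$ write $C_J=\bigcup_{i\in J}C_i$. Then
$$H\cap C_J\subset Z^{\qc},\qquad\text{where } Z=H\cap C_J\cap(K\cup C_{J^c}).$$
\end{theorem}

\begin{proof}
We zoom in on an approximate solution and stop at the first scale at which it is about to leave $C_J$ or to reach $K$. For a dyadic square $S=x_S+\rho\Omega$, put $u^S(y)=(u(x_S+\rho y)-u(x_S))/\rho$. The distance between two continuous maps $w,w'$ on $\overline\Omega$ vanishing at $0$ will be the diameter of $(w-w')(\overline\Omega)$. Rescaling both maps to one of the four children of $\Omega$ at most doubles this distance.

Let $\mathcal E_i$ be the set of restrictions to $\overline\Omega$ of the entire solutions for $H\cap C_i$ which vanish at $0$. It is invariant under rescaling to a child. Since $(H\cap C_i)^{\qc}=H\cap C_i$, it is compact by Fact 2 and the Arzel\`a--Ascoli theorem. Let $\mathcal E=\bigcup_{i\in J}\mathcal E_i$, and let $\mathcal F$ be the union of $\bigcup_{i\notin J}\mathcal E_i$ with the set of linear maps belonging to $K$. Both sets are compact, and every map in $\mathcal E\cap\mathcal F$ has gradient in $Z$ almost everywhere.

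Take $A\in H\cap C_J$ and $u_j\to Ax$ as in Fact 1, and extend $u_j-Ax$ periodically to $\R^2$. Let $h_j=\dist(\nabla u_j,K)$ and choose positive $\epsilon_j\to0$ with $\int_\Omega h_j\le\epsilon_j^2$. Let $G_j$ be the set of $x\in\Omega$ such that $h_j$ has mean at most $\epsilon_j$ on every disc centered at $x$. By periodicity and the Hardy--Littlewood maximal inequality, $|\Omega\setminus G_j|=O(\epsilon_j)$.

We claim that there are $\delta_j\to0$ such that $u_j^S$ is within $\delta_j$ of $\bigcup_i\mathcal E_i$ for every dyadic $S\subset\Omega$ meeting $G_j$. Indeed, if $S_j$ meets $G_j$, then the maps $u_j^{S_j}$, regarded on all of $\R^2$, are uniformly Lipschitz and satisfy $\dist(\nabla u_j^{S_j},K)\to0$ in $L^1_{\rm loc}$. By Fact 2, every subsequence has a further subsequence converging to an entire solution for $H$, and the hypothesis gives the claim. We enlarge $\delta_j$ so that $\delta_j\ge2\epsilon_j$ and $u_j^\Omega$ is within $\delta_j$ of the linear map $A\in\mathcal E$.

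Let $\mathcal S_j$ consist of the maximal dyadic squares $S\subset\Omega$ among those which meet $G_j$ and have $u_j^S$ within $\delta_j$ of $\mathcal F$. At almost every $x\in G_j$ the map $u_j$ is differentiable and $h_j(x)\le\epsilon_j$, so all small dyadic squares containing $x$ have these two properties. Hence $\mathcal S_j$ covers almost all of $G_j$. If $S\in\mathcal S_j$ has a parent $S'\subset\Omega$, then $u_j^{S'}$ is not within $\delta_j$ of $\mathcal F$, so by the claim it is within $\delta_j$ of $\mathcal E$. Thus $u_j^S$ is within $2\delta_j$ of both $\mathcal E$ and $\mathcal F$, and this also holds if $S=\Omega$. By compactness, there are positive $\eta_j\to0$ such that for large $j$ and each $S\in\mathcal S_j$, the map $u_j^S$ is within $\eta_j$ of some $w_S\in\mathcal E\cap\mathcal F$.

Let $\chi_j=\min\{1,\eta_j^{-1/2}\dist(\cdot,\partial\Omega)\}$. Choose finitely many squares of $\mathcal S_j$ of total area at least $|G_j|-\epsilon_j$, and modify $u_j$ on each of them by replacing $u_j^S$ with $u_j^S+\chi_j(w_S-u_j^S)$. The new maps are uniformly Lipschitz and equal $Ax$ on $\partial\Omega$. Their gradients lie in $Z$ outside a set of area $O(\epsilon_j+\eta_j^{1/2})$. Therefore $A\in Z^{\qc}$ by Fact 1.
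\end{proof}

We next describe the sets to which Theorem \ref{local} will be applied. Their upper rows form $k$ cycles of rank-one segments, each a $T_L$ configuration in the sense of \cite{KMS}, glued at one point. We call these cycles \emph{petals}.

Fix $k\ge1$ and an even $L\ge6$. Choose $2k$ pairwise linearly independent rational row vectors $n_{r,0},n_{r,1}\in\R^2$, $1\le r\le k$. For $i\in\mathbb Z/L$ let $n_{r,i}=n_{r,i\bmod2}$, and let $\tau_{r,i}$ be the column vector with $n_{r,i}\tau_{r,i}=0$ and $n_{r,i+1}\tau_{r,i}=1$. Given $z=(z_{r,i})\in(\R^{\mathbb Z/L})^k$ and a matrix $X$ with two columns, we write $(z;X)$ for the matrix whose rows are the $kL$ vectors $z_{r,i}n_{r,i}$ followed by the rows of $X$. We call $z$ the \emph{control} and $X$ the \emph{data}.

Let $\mathbf e_i$ be the standard basis of $\R^{\mathbb Z/L}$, and let $o$ be the control with all $k$ components equal to $\mathbf e_0+\mathbf e_1$. The \emph{state} $c_{r,i}$ is obtained from $o$ by changing the $r$th component to $\mathbf e_i+\mathbf e_{i+1}$, so that $c_{r,0}=c_{r,L}=o$. The \emph{move} $e=(r,i)$ has \emph{tail} $c_{r,i}$, \emph{head} $c_{r,i+1}$, and \emph{exit} $p_e=2c_{r,i}-c_{r,i+1}$. These lie on the line $\ell_e$ of controls which agree with $o$ outside the $r$th component and whose $r$th component is
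$$\sigma\mathbf e_i+\mathbf e_{i+1}+(1-\sigma)\mathbf e_{i+2},\qquad \sigma\in\R.$$
From this formula, the only states on $\ell_e$ are the head and tail of $e$, and the lines of two different moves can meet only in a state. In particular $p_e$ lies on no other line. All exits have the same Euclidean norm. Two distinct matrices $(z;X)$ and $(z';X')$ with $z,z'\in\ell_e$ and $X\tau_e=X'\tau_e$ are rank-one connected, since their difference annihilates $\tau_e$.

A \emph{flower set} is a finite set $K$ of matrices $(z;X)$ in which every control is an exit. For such a set we write $H=K^{\qc}$ and $H(z)=\{X:(z;X)\in H\}$, and we define $K(z)$ similarly. Since the exits lie on a sphere, $H(p_e)\subset\conv K(p_e)$.

\begin{lemma}\label{lines}
If $K$ is a flower set, then the hypothesis of Theorem \ref{local} holds for the sets $C_e=\{(z;X):z\in\ell_e\}$.
\end{lemma}

\begin{proof}
By convexity, every element of $H$ has the form $(z;X)$. On $K$ we have
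\begin{align*}
&\textstyle\sum_{i\text{ even}}z_{r,i}=\sum_{i\text{ odd}}z_{r,i}=1,\\
&z_{r,i}z_{r,j}=0\quad\text{if $i-j$ is odd and $i-j\ne\pm1$ in $\mathbb Z/L$},\\
&(z_{r,i}-o_{r,i})(z_{r',j}-o_{r',j})=0\quad\text{if }r\ne r'.
\end{align*}
Each product of two coordinates occurring here is a multiple of a minor, because the corresponding row vectors are independent. Hence the relations hold on $H$.

For an entire solution, $z_{r,i}$ is a function of $n_{r,i}x$ alone. If two functions of independent linear forms have product zero almost everywhere, then one of them vanishes almost everywhere by Fubini's theorem. The third relation therefore shows that the control agrees with $o$ outside a single component $r$. Let $U$ and $W$ be the sets of even and of odd $i$ for which $z_{r,i}$ is not almost everywhere zero. They are nonempty, and each element of $U$ is adjacent to each element of $W$ in the cycle $\mathbb Z/L$. As $L\ge6$, one of them is a singleton $\{i+1\}$ and the other is contained in $\{i,i+2\}$. By the first relation, the control lies on $\ell_{r,i}$.
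\end{proof}

The next lemma lets us follow an arbitrary microstructure one move at a time.

\begin{lemma}\label{step}
Let $K$ be a flower set, $c$ a state, and $X\in H(c)$. There is a nonempty set of moves $e$ with tail $c$, with weights $\alpha_e>0$ summing to $1$, and probability measures $\mu_e^-$ on $\conv K(p_e)$ and $\mu_e^+$ on $H(\operatorname{head}e)$, such that
\begin{enumerate}
\item[(a)] the measure $\frac12\sum_e\alpha_e(\mu_e^-+\mu_e^+)$ represents $X$;
\item[(b)] the barycenters $X_e^\pm$ of $\mu_e^\pm$ satisfy $X_e^-\tau_e=X_e^+\tau_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem \ref{local} to the set $J$ of moves with head or tail $c$. The state $c$ is not an exit and lies on no line outside $J$. Hence $(c;X)$ is represented by a measure $\nu$ on $H$ for which the control is always the exit of a move in $J$, or the endpoint of such a move other than $c$.

Suppose that $e=(r,i)$ has head $c$. The coordinate $z_{r,i}$ equals $1$ at the tail of $e$ and $2$ at $p_e$. It vanishes at $c$ and on the other lines of $J$. Its mean is zero, so $\nu$ gives no mass to these two controls.

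Now suppose that $e=(r,i)$ has tail $c$. The coordinate $z_{r,i+2}$ equals $1$ at the head of $e$ and $-1$ at $p_e$. It vanishes at $c$ and at all the other remaining controls. Thus the head and the exit have the same mass $\alpha_e/2$. We discard $e$ if $\alpha_e=0$, and otherwise let $\mu_e^+$ and $\mu_e^-$ be the conditional distributions of the data at the head and at the exit. A quasiconvex function of the data is a quasiconvex function of the whole matrix, which gives (a). As functions of $(z;X')$, the entries of $z_{r,i+2}X'\tau_e$ are multiples of minors. They vanish at $(c;X)$, so they have mean zero, which gives (b).
\end{proof}

A state $c\ne o$ is the tail of only one move $e$. Taking convex combinations in Lemma \ref{step}, we find that for every $X\in\conv H(c)$ there is a matrix $X^-$ with
\begin{equation}\label{mean}
X^-\in\conv K(p_e),\qquad X^-\tau_e=X\tau_e,\qquad 2X-X^-\in\conv H(\operatorname{head}e).
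\end{equation}

\section{Infinite Lamination}

In this section we show that compactness can depend on whether a run of the Euclidean algorithm continues forever. A \emph{rational family} is a family of $N$-element subsets of $\R^{m\times2}$, for some fixed $m$ and $N$, whose elements are affine functions of the parameters with rational coefficients.

\begin{theorem}\label{euclid}
There is a rational family $K_t$, $t\in\R$, of sets without rank-one connections such that $K_t$ fails to have compactness if and only if $t$ is an infinite continued fraction $[0;a_1,a_2,\dots]$ with every $a_j\in\{1,2\}$.
\end{theorem}

It is no harder to model a general class of algorithms. A \emph{program} in $\R^d$ is a finite list of \emph{instructions} $(P_r,g_r)$, where $P_r$ is the convex hull of finitely many rational points and $g_r$ is an invertible rational affine map of $\R^d$. An \emph{infinite run} from $\xi_0$ is a sequence $\xi_0,\xi_1,\dots$ such that for each $j$ there is an $r$ with $\xi_j\in P_r$ and $\xi_{j+1}=g_r(\xi_j)$. We first model a program by a set which is allowed to have rank-one connections.

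\begin{lemma}\label{model}
From a program in $\R^d$ one can compute a finite set $K$ of rational matrices with two columns and a rational affine map $\xi\mapsto A(\xi)$ for which the following are equivalent: {\rm (i)} there is an infinite run from $\xi$; {\rm (ii)} $A(\xi)\in K^{\rc}$; {\rm (iii)} $A(\xi)\in K^{\qc}$.
\end{lemma}

\begin{proof}
We first normalize the program. Replace $\xi$ by $(\xi,1,0)$ and $P_r$ by $P_r\times\{(1,0)\}$. Replace the map $g_r(\xi)=M\xi+b$ by the linear map $(\xi,v,w)\mapsto(M\xi+vb,v,\gamma w)$, with $\gamma\in\mathbb Q$ chosen so that the new map satisfies $\det(-4^{-5}g_r)=1$. This does not affect the runs, and we keep the letter $d$ for the new dimension. By \cite{GHR}, a square matrix of determinant $\pm1$ over any field is a product of at most four involutions. Allowing the identity as a factor, we can find by exhaustive search rational matrices $R_{r,j}$ with
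$$g_r=4^5R_{r,4}R_{r,3}R_{r,2}R_{r,1}R_{r,0},\qquad R_{r,j}^2=\Id,\qquad R_{r,0}=-\Id.$$

We use one petal of length $L=20$ for each instruction, divided into five \emph{rounds} of four moves. To the move $e=(r,i)$, $0\le i<20$, we attach the projection $\Pi=\frac12(\Id-R_{r,\lfloor i/4\rfloor})$. The data are $2d\times2$ matrices, viewed as linear maps $X:\R^2\to\R^d\otimes\R^2$, and operators on $\R^d$ act on the first factor. A vector $\xi$ is encoded by the map $\iota(\xi):\tau\mapsto\xi\otimes\tau$. We set $E=\iota(\R^d)$ and $A(\xi)=(o;\iota(\xi))$.

Within the $r$th petal we write $\tau_i$ for $\tau_{r,i}$ and describe $X$ by the pair $(x,y)=(X\tau_1,X\tau_0)$. The move $e$ splits $X$ into a part $T_eX$, which is left at the exit, and a part $F_eX$, which goes on to the head.

\smallskip
Even moves: $T_e(x,y)=(2\Pi y,\ y)$ and $F_e(x,y)=(2x-2\Pi y,\ y)$.

\smallskip
Odd moves: $T_e(x,y)=(x,\ -2\Pi x)$ and $F_e(x,y)=(x,\ 2y+2\Pi x)$.

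\smallskip
\noindent In both cases $X=\frac12(T_eX+F_eX)$, the three matrices agree on $\tau_e$, and $F_e$ is invertible. Moreover $T_eX$ is the only element of $\im T_e$ which agrees with $X$ on $\tau_e$. On $\ker\Pi$, the four maps $F_e$ of a round multiply $(x,y)$ by $4$. On $\im\Pi$ they act by
\begin{equation}\label{round}
\begin{split}
(x,y)&\mapsto(2x-2y,\ y)\mapsto(2x-2y,\ 4x-2y)\\
&\mapsto(-4x,\ 4x-2y)\mapsto(-4x,\ -4y).
\end{split}
\end{equation}
Thus round $j$ multiplies $X$ by $4R_{r,j}$. Writing $\Phi_{r,i}=F_{r,i-1}\cdots F_{r,0}$, we obtain $\Phi_{r,4j}E=E$ and $\Phi_{r,20}\,\iota(\xi)=\iota(g_r\xi)$.

For each $e=(r,i)$ we choose a rational polytope $Q_e$ with
$$T_e\Phi_{r,i}\,\iota(P_r)\subset Q_e\subset\im T_e$$
which lies in the rank-one convex hull of its vertices. In the first round we take $Q_e=T_e\Phi_{r,i}\,\iota(P_r)$. This is permitted because $\Pi=\Id$ there, so all elements of $\im T_e$ annihilate a common nonzero vector. In the later rounds, $\im T_e$ has a rational basis of rank-one matrices, obtained by taking $X\tau_e$ in $\im\Pi\otimes\R^2$ or in $\ker\Pi\otimes\R^2$. We let $Q_e$ be a large parallelepiped with edges parallel to this basis. Finally, $K$ is the flower set of all $(p_e;V)$ with $V$ a vertex of $Q_e$.

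Assume (i), and let $f\le0$ on $K$ be rank-one convex. Then $f(p_e;X)\le0$ for $X\in Q_e$. For $\xi\in P_r$, convexity along the segment of the move $(r,i)$ gives
$$f(c_{r,i};\Phi_{r,i}\,\iota(\xi))\le\tfrac12f(c_{r,i+1};\Phi_{r,i+1}\,\iota(\xi)).$$
Along an infinite run we get $f(A(\xi_0))\le2^{-20j}f(A(\xi_j))$. The $\xi_j$ are bounded, so $f(A(\xi_0))\le0$. This proves (ii), which implies (iii).

It remains to show that (iii) implies (i). Whenever we apply Lemma \ref{step}, we put $Y_e=\frac12(X_e^-+X_e^+)$. Since $X_e^-\in Q_e$, part (b) gives $X_e^-=T_eY_e$ and $X_e^+=F_eY_e$. Likewise, (\ref{mean}) says that $T_eX\in Q_e$ and $F_eX\in\conv H(\operatorname{head}e)$.

We first check that the data always encode a vector. Apply Lemma \ref{step} to $X\in H(o)$, let $e=(r,0)$ be one of the resulting moves, and write $Y_e=(x,y)$. Two applications of (\ref{mean}) show that $T_{r,i}\Phi_{r,i}Y_e\in Q_{r,i}$ for $i=0,1,2$. Evaluating on $\tau_i$ and using (\ref{round}), we find $\zeta,\zeta',\zeta''\in P_r$ with
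$$y=\zeta\otimes\tau_0,\qquad x-y=\zeta'\otimes(\tau_1-\tau_0),\qquad 2x-y=\zeta''\otimes(2\tau_1-\tau_0).$$
The identity $2x-y=2(x-y)+y$ forces $\zeta=\zeta'=\zeta''$. Hence
\begin{equation}\label{guard}
Y_e\in\iota(P_r).
\end{equation}
As $X=\sum_e\alpha_eY_e$, it follows that $H(o)\subset E$. If $X\in H(c_{r,i})$ with $0<i<20$, then repeated use of (\ref{mean}) gives $F_{r,19}\cdots F_{r,i}X\in\conv H(o)\subset E=\Phi_{r,20}E$. Therefore $H(c_{r,i})\subset\Phi_{r,i}E$ for $0\le i\le 20$.

We now rule out averaging between different vectors, by the classical device of a positive definite combination of minors (compare \cite{Sverak2}). Apply Lemma \ref{step} to any state $c$ and any $X\in H(c)$. All moves with tail $c$ have the same projection $\Pi$. Choose a basis $\lambda_1,\dots,\lambda_d$ of linear forms on $\R^d$ with $\lambda_l\Pi\in\{0,\lambda_l\}$, and define
$$q(X')=\sum_{l=1}^d\det\big((\lambda_l\otimes\Id)X'\big).$$
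This quadratic form is a linear combination of minors, so it is affine on rank-one lines. For any move $e$ with projection $\Pi$ it vanishes on $\im T_e$, and consequently $q\circ F_e=2q$. It is positive definite on $E$, since $q(\iota(\xi))=\sum_l\lambda_l(\xi)^2$. Counting from the start of the round, we see that $q$ is positive definite on $\Phi_{r,i+1}E$ for every move $(r,i)$ with tail $c$.

By Lemma \ref{step}(a), the function $q(\,\cdot-X)$ has mean zero. We expand it about the barycenters $X_e^\pm$. Using that $q=0$ on $\im T_e$ and that $X_e^+-X_e^-$ has rank at most one, we obtain
$$0=\sum_e\alpha_e\Big(q(Y_e-X)+\frac12\int q(X'-X_e^+)\,d\mu_e^+(X')\Big).$$
Here $Y_e-X$ lies in $E$ if $c=o$ and is zero otherwise, while $X'-X_e^+\in\Phi_{r,i+1}E$ for $e=(r,i)$. Every term is therefore nonnegative and must vanish. We conclude that $Y_e=X$ and that $\mu_e^+$ is a point mass, so $F_eX\in H(\operatorname{head}e)$.

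Now let $\iota(\xi)\in H(o)$. By (\ref{guard}) and the last paragraph, there is an $r$ with $\xi\in P_r$ and $F_{r,0}\,\iota(\xi)\in H(c_{r,1})$. Following the petal to its end gives $\iota(g_r\xi)\in H(o)$. Repeating this produces an infinite run.
\end{proof}

The set just constructed has rank-one connections along the edges of the $Q_e$, so it fails to have compactness whatever the program does. To remove them, we delete every element of $K$ and supply a petal which recharges that element from $A$. The elements of $K$ then reappear in the hull only if $A$ does.

\begin{lemma}\label{recharge}
Let $K=\{B_1,\dots,B_k\}\subset\mathbb Q^{m\times2}$. One can compute a rational family $K[A]$, with parameter $A\in\R^{m\times2}$, of $6k$-element subsets of $\R^{(6k+m)\times2}$ without rank-one connections, such that
\begin{enumerate}
\item[(a)] if $A\in K^{\rc}$, then $K[A]^{\rc}\ne K[A]$ and $K[A]$ does not have compactness;
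\item[(b)] if $A\notin K^{\qc}$, then $K[A]^{\qc}=K[A]$ and $K[A]$ has compactness.
\end{enumerate}
\end{lemma}

\begin{proof}
We take $k$ new petals of length $L=6$, with data in $\R^{m\times 2}$. Put
$$X_{r,0}=X_{r,1}=B_r,\qquad X_{r,3}=X_{r,4}=X_{r,5}=X_{r,6}=A,$$
and let $X_{r,2}$ agree with $B_r$ on $\tau_{r,1}$ and with $A$ on $\tau_{r,2}$. Then $X_{r,i}$ and $X_{r,i+1}$ agree on $\tau_{r,i}$ for $0\le i\le5$. Define the flower set
$$K[A]=\{(p_{r,i};\,2X_{r,i}-X_{r,i+1}):1\le r\le k,\ 0\le i\le5\}.$$
Its elements lie over distinct exits. No line $\ell_e$ contains two exits, so Lemma \ref{lines} shows that there are no rank-one connections.

Let $A\in K^{\rc}$, and let $f\le0$ on $K[A]$ be rank-one convex. Going around the $r$th petal gives $f(o;B_r)\le2^{-6}f(o;A)$. Since $f(o;\cdot)$ is rank-one convex,
$$f(o;A)\le\max_rf(o;B_r)\le2^{-6}f(o;A).$$
Hence $f(o;A)\le0$. Thus $(o;A)\in K[A]^{\rc}\setminus K[A]$, which proves (a).

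Now let $A\notin K^{\qc}$ and write $H=K[A]^{\qc}$. Suppose that $1\le i\le4$ and $X_{r,i}+\Delta\in H(c_{r,i})$. By (\ref{mean}), $\Delta\tau_{r,i}=0$ and $X_{r,i+1}+2\Delta\in\conv H(c_{r,i+1})$. A second application gives $\Delta\tau_{r,i+1}=0$, so $\Delta=0$. In particular $H(c_{r,1})\subset\{B_r\}$ and $H(c_{r,4})\subset\{A\}$.

Choose a quasiconvex $f$ on $\R^{m\times2}$ with $f\le0$ on $K$ and $f(A)=1$. The data at the exits $p_{r,0}$, $p_{r,5}$ and $p_{r,4}$ are $B_r$, $A$ and $A$ respectively. Lemma \ref{step}(a) therefore gives, in turn,
$$f\le0\text{ on }H(o),\qquad f\le\tfrac12\text{ on }H(c_{r,5}),\qquad f\le\tfrac34\text{ on }H(c_{r,4}).$$
It follows that $H(c_{r,4})$ is empty for every $r$. By Lemma \ref{step}, if $H(c)$ is nonempty for a state $c$, then $H(\operatorname{head}e)$ is nonempty for some move $e$ with tail $c$. Every sufficiently long path of moves visits some $c_{r,4}$, so $H(c)$ is empty for all states $c$.

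Apply Theorem \ref{local} with $J=\{e\}$. The lines meet only in states, so $Z$ consists of the single element of $K[A]$ over $p_e$, and $H\cap C_e=Z$. The sets $C_e$ cover $H$, by Lemma \ref{lines} applied to linear maps. Therefore $H=K[A]$.

Finally, let $u_j$ be an approximate solution for $K[A]$. After subtracting constants and passing to a subsequence, $u_j\to u$ uniformly, and $\nabla u\in K[A]$ almost everywhere by Fact 2. Let $z_j(x)$ be the control of a measurably chosen nearest point of $K[A]$ to $\nabla u_j(x)$, and let $z(x)$ be the control of $\nabla u(x)$. Then $z_j\to z$ weakly in $L^2$. All exits have the same norm, so the convergence is strong. An element of $K[A]$ is determined by its control, and hence $\nabla u_j\to\nabla u$ in $L^1$.
\end{proof}

Together, Lemmas \ref{model} and \ref{recharge} attach to each program a rational family $K[A(\xi)]$ without rank-one connections such that
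\begin{equation}\label{equiv}
\begin{split}
\text{there is no infinite run from }\xi&\iff K[A(\xi)]\text{ has compactness}\\
&\iff K[A(\xi)]^{\rc}=K[A(\xi)].
\end{split}
\end{equation}

\begin{proof}[Proof of Theorem \ref{euclid}]
We use the Euclidean algorithm with quotients restricted to $1$ and $2$. For $r=1,2$ let
$$P_r=\{(v,w)\in[0,1]^2:rv\le w\le(r+1)v\},\qquad g_r(v,w)=(w-rv,\ v),$$
and set $K_t=K[A(t,1)]$. Consider an infinite run $(v_j,w_j)$ from $(t,1)$ which uses the instructions $a_1,a_2,\dots$. If $w_j>0$, then $w_{j+1}=v_j>0$, so all coordinates are positive. The ratios $t_j=v_j/w_j$ satisfy $t_{j-1}=1/(a_j+t_j)$, and hence $t=[0;a_1,a_2,\dots]$. Conversely, for such a $t$ the Euclidean algorithm applied to $(t,1)$ is an infinite run. The theorem now follows from (\ref{equiv}).
\end{proof}

The exceptional parameters in Theorem \ref{euclid} form an uncountable set containing no interval. A semialgebraic condition on $N$ matrices which implies failure of compactness can hold for only finitely many $K_t$. Thus the $N$-tuples without compactness do not even form a countable union of semialgebraic sets.

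For example, define a \emph{finite configuration} for $K$ to be a finite nonempty set $S$, disjoint from $K$, each point of which is interior to a rank-one segment with endpoints in $S\cup K$. The inner vertices of a $T_L$ configuration form such a set, and the maximum principle shows that $S\subset K^{\rc}$ always holds. The existence of a finite configuration of a given size is a semialgebraic condition. Hence uncountably many $K_t$ support microstructure although they have no finite configuration.

\section{Undecidability via Turing Machines}

We now apply (\ref{equiv}) to a universal program. Let $M_1,M_2,\dots$ be a standard enumeration of the Turing machines which start on a blank tape and may read bits from two infinite input streams. By the \emph{halting problem} we mean the set of $j$ for which $M_j$ halts when both streams consist of zeros. The simulation of machines by piecewise affine maps is due to Moore \cite{Moore} and to Koiran, Cosnard and Garzon \cite{KCG}. We include the version that we need.

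\begin{lemma}\label{lower}
There is a program in $\R^5$ and a rational affine map $\xi:\R^2\to\R^5$ such that
\begin{enumerate}
\item[(a)] there is no infinite run from $\xi(1-3^{-j},0)$ if and only if $j$ belongs to the halting problem;
\item[(b)] for each compact $\Sigma\subset[0,1]$ there is an $s\in[0,1]$ such that there is an infinite run from $\xi(s,t)$ if and only if $t\in\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a machine with finitely many internal states, three infinite stacks of bits, and an input stream. The first two stacks initially contain zeros and serve as the two halves of a tape. The machine removes a block $1^j0$ from the third stack. It then simulates $M_j$, using the rest of the third stack and its own input as the two streams.

We record the internal state as an integer in the first coordinate. In the next three coordinates we record each stack $(b_1,b_2,\dots)$ as $v=\sum_i2b_i3^{-i}$. The last coordinate is a number $t$ whose binary digits form the input. Pushing a bit $b$ is the map $v\mapsto(v+2b)/3$. Popping $b$ is the map $v\mapsto3v-2b$, allowed when $2b\le3v\le2b+1$. Reading $b$ is the map $t\mapsto2t-b$, allowed when $b\le2t\le b+1$. A change of internal state translates the first coordinate. We require in every instruction that the first coordinate have the appropriate value and that the other four lie in $[0,1]$. Each transition thus becomes an instruction, and we give none for the halting state. Let $\xi(s,t)$ be the initial point with third stack $s$ and input $t$.

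The number $1-3^{-j}$ encodes the stack $1^j000\cdots$, and $t=0$ can only be read as a stream of zeros. This gives (a).

For (b), choose $M_j$ to work as follows. At stage $l$ it reads from the first stream a table of $2^l$ bits, indexed by the closed dyadic intervals of length $2^{-l}$ in $[0,1]$. It then reads the $l$th digit of $t$, and halts if the table entry of the interval determined by the digits so far is zero. Let $s$ encode $1^j0$ followed by the tables which mark the intervals meeting $\Sigma$. If $t\in\Sigma$, the machine never halts. If $t\in[0,1]\setminus\Sigma$, it halts on every binary expansion of $t$, because $\Sigma$ is closed. If $t\notin[0,1]$, no instruction applies.
\end{proof}

For microstructures which are laminates, there is a matching upper bound.

\begin{lemma}\label{upper}
The finite sets $K\subset\mathbb Q^{m\times2}$ with $K^{\rc}=K$ are recursively enumerable.
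\end{lemma}

\begin{proof}
Choose rational $\rho,R>0$ so that the closed balls of radius $\rho$ about the points of $K$ are disjoint and lie in $\{|X|\le R\}$. Let
$$Y=\{X:|X|\le R,\ \dist(X,K)\ge\rho\}.$$
We search for finitely many rational polynomials $f_i$ which are rank-one convex on $\{|X|\le2R\}$, negative on $K$, and satisfy $\max_if_i>0$ on $Y$. Each candidate can be checked by Tarski's decision procedure for the real field.

Suppose that $K^{\rc}=K$. For each point of $Y$ there is a rank-one convex function which is positive there and negative on $K$. We mollify it, add a small multiple of $|X|^2$, and approximate the result in $C^2$ on $\{|X|\le2R\}$ by a rational polynomial. Since $Y$ is compact, finitely many of these polynomials suffice, and the search succeeds.

Conversely, suppose that it succeeds, and let $h(X)=C(|X|^2-2R^2)$ with $C$ large. The function equal to $\max\{f_i,h\}$ for $|X|\le2R$ and to $h$ elsewhere is rank-one convex, and it agrees with $f_i$ for $|X|\le R$. Hence $K^{\rc}$ misses $Y$ and lies in the union of the open balls of radius $\rho$ about $K$. Applying (\ref{kirch}) to each ball gives $K^{\rc}=K$.
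\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
There are integers $m$ and $N$ with the following properties.
\begin{enumerate}
\item[(a)] No algorithm decides whether a set $K$ of $N$ integer $m\times2$ matrices without rank-one connections has compactness.
\item[(b)] For such sets, deciding whether $K^{\rc}=K$ is many-one equivalent to the halting problem.
\item[(c)] For every compact $\Sigma\subset[0,1]$ there is a family of $N$-element subsets of $\R^{m\times2}$ without rank-one connections, depending affinely on $t\in\R$, for which compactness fails exactly when $t\in\Sigma$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $K_{s,t}=K[A(\xi(s,t))]$ be the rational family attached to the program of Lemma \ref{lower}. This fixes $m$ and $N$. From $j$ we can compute $K_{1-3^{-j},0}$ and multiply it by a common denominator, which affects none of the properties in question. By (\ref{equiv}) and Lemma \ref{lower}(a), this reduces the halting problem to each of the problems in (a) and (b). The reverse reduction in (b) comes from Lemma \ref{upper}. Part (c) follows from (\ref{equiv}) and Lemma \ref{lower}(b).
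\end{proof}

The sets of integer matrices which have a finite configuration are recursively enumerable, whereas the complement of the halting problem is not. So the reduction also shows that there are sets of \emph{integer} matrices with no rank-one connection and no finite configuration which fail to have compactness.

Part (a) extends to maps $\R^n\to\R^{m'}$ for all $n\ge2$ and $m'\ge m$, by appending zero rows and columns to our sets. Oscillating sequences extend trivially. In the other direction, a quasiconvex function of a submatrix is quasiconvex, so a trivial hull stays trivial, and the last paragraph of the proof of Lemma \ref{recharge} applies in any dimension.

Two questions seem natural. Our value of $m$ is very large, while the problem is decidable for $m=2$ by \cite{FS}. Is it already undecidable for $3\times2$ matrices? Also, our results concern approximate solutions. Kirchheim and Preiss found five matrices without rank-one connections for which $\nabla u\in K$ has a non-affine Lipschitz solution; see \cite{Kirchheim}. Is the existence of such an exact solution undecidable as well?

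\end{document}
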